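\documentclass[12pt,reqno]{amsart}
\usepackage[letterpaper,margin=0.9in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Further question}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Vir}{\mathfrak V}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\out}{\mathfrak o}
\newcommand{\F}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\dd}{\partial}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\diver}{\operatorname{div}}
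\newcommand{\rk}{\operatorname{rk}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\OO}{\operatorname{O}}
\setlist[enumerate]{leftmargin=*,itemsep=3pt,topsep=5pt}

\title[Free subalgebras and monodromy]{Free subalgebras, monodromy, and the classification of superconformal algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 17B65, 17B70; Secondary 17B68}
\keywords{Superconformal Lie superalgebra, Virasoro algebra, free subalgebra, linearly compact Lie superalgebra, monodromy}

\begin{document}
\begin{abstract}
We prove that a simple $\Z$-graded Lie superalgebra with finite-dimensional
components, containing the centerless Virasoro algebra as a graded
subalgebra, either contains a free Lie algebra of rank two or belongs to an
explicit list. The same alternative holds for gradings by generalized
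$L_0$-eigenspaces with spectrum in finitely many cosets of $\Z$. No growth
condition is assumed, and $L_0$ need not be diagonalizable. The list consists
of the Witt, special, contact, and Cheng--Kac algebras, together with one
logarithmic special algebra for each positive even number of odd variables.
The logarithmic algebras are absent from the graded form of the
Kac--van de Leur conjecture. We also determine which members of the list are
isomorphic. This strengthens, and proves independently, the exhaustion
theorem of Chen, Liu, and Yang.
\end{abstract}
\maketitle
{\footnotesize\tableofcontents}

\section{Introduction}\label{sec:intro}
Kac and van de Leur \cite{KvdL} conjectured a list of the simple Lie
superalgebras that contain the centerless Virasoro algebra and have the same
growth. With the Cheng--Kac algebra \cite{ChengKac} added, the list was proved
complete by Chen, Liu, and Yang \cite[Theorem~1.2]{CLY}, who built on
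\cite{Billig} and \cite{FK}. Their theorem assumes that $L_0$ acts diagonally,
with uniformly bounded multiplicities and with spectrum in finitely many
cosets of $\Z$. For integral spectrum they deduce the bound from commutator
growth $e^{o(\sqrt j)}$, and they construct a simple example of exponential
growth. They ask where the growth threshold lies and which members of the
list are isomorphic \cite[Further questions~1 and~2]{CLY}.

We answer both questions for simple algebras, and we remove the
diagonalizability hypothesis. Removing it adds one family to the list.

The ground field is $\C$. Ideals, gradings, and isomorphisms respect parity.
The centerless Virasoro algebra $\Vir$ has basis $L_n$, $n\in\Z$, with
$[L_m,L_n]=(m-n)L_{m+n}$. For a $\Vir$-module $M$, let $M[k]$ be the
\emph{generalized} eigenspace of $L_0$ with eigenvalue $-k$. Its elements have
\emph{weight} $k$.

\begin{definition}
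Let $L$ be a Lie superalgebra with $\Vir\subseteq L_{\bar0}$. A
\emph{Virasoro grading} is a grading $L=\bigoplus_{\gamma\in\Gamma}L^\gamma$
by an abelian group such that every $L^\gamma$ is finite-dimensional and
$L_n\in L^{n\delta}$ for some $\delta\in\Gamma$ and all $n$. It has
\emph{finite type} if its support meets only finitely many cosets of
$\Z\delta$.
\end{definition}

There are two main examples. The choice $\Gamma=\C$, $L^k=L[k]$ includes the
setting of \cite{Billig,CLY}. The choice $\Gamma=\Z$ is the setting of
Mart\'inez, Mathieu, and Zelmanov \cite{MMZ}, with $\Vir$ understood to be a
graded subalgebra. There the grading may be outer, and finite type is
automatic.

To state the list, put $A=\C[t,t^{-1}]$, $D=t\dd_t$, and
\[
 W(1,N)=\Der\bigl(A\otimes\Lambda(\xi_1,\ldots,\xi_N)\bigr),\qquad
 \nu=\xi_1\cdots\xi_N,\qquad E=\sum_i\xi_i\dd_i,
\]
where $\dd_i=\dd/\dd\xi_i$. The divergence of a homogeneous field
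$f\dd_t+\sum g_i\dd_i$ is $\dd_tf+\sum(-1)^{p(g_i)}\dd_ig_i$. For an even
density $F$, let $\mathfrak S(F)=\{X\in W(1,N):\diver(FX)=0\}$. For
$\epsilon\in\{0,1\}$, let $\mathfrak K_\epsilon\subseteq W(1,N)$ consist of
the fields that preserve, up to a factor, the form
\begin{equation}\label{eq:contact}
 t^{-1}dt-\sum_{i<N}\xi_i\,d\xi_i-t^{-\epsilon}\xi_N\,d\xi_N.
\end{equation}
An infinite-dimensional simple Lie superalgebra acts trivially on its
finite-dimensional modules. Hence an infinite-dimensional simple subalgebra
of finite codimension in a Lie superalgebra $\mathfrak G$ is an ideal and is
unique. When it exists, we denote it by $\mathfrak G^\circ$. Set
\[
 S'_B(1,N)=\mathfrak S(t^B)^\circ,\qquad
 S^{\log}(1,N)=\mathfrak S\bigl(t^{-1}(1+\nu)\bigr)^\circ,\qquad
 K^\epsilon(1,N)=\mathfrak K_\epsilon^\circ,
\]
where $N$ is even in the second case. The first and third are the usual
derived special and contact algebras.

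\begin{theorem}\label{thm:main}
Let $L$ be a simple Lie superalgebra with a Virasoro grading of finite type.
Exactly one of the following holds.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The even part of $L$ contains a free Lie algebra on two homogeneous
generators of the same degree.
\item $L$ is isomorphic to one of
\[
\begin{gathered}
 W(1,N)\quad(N\ge0,\ N\ne1),\qquad
 K^\epsilon(1,N)\quad(N\ge1,\ \epsilon\in\{0,1\}),\qquad CK(6),\\
 S'_B(1,N)\quad(N\ge2,\ B\in\C),\qquad
 S^{\log}(1,N)\quad(N\ge2\text{ even}).
\end{gathered}
\]
\end{enumerate}
Every algebra in \textup{(b)} is simple and has a Virasoro $\Z$-grading with
components of bounded dimension. Two entries are isomorphic if and only if
they are equal or are $S'_B(1,N)$ and $S'_{B'}(1,N)$ with $B'\in\pm B+\Z$.
\end{theorem}

We omit $W(1,1)$ because it is isomorphic to $K^0(1,2)$. Alternative (a)
occurs for the example in \cite[Theorem~1.4]{CLY}. It forces exponential
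growth, so the following consequence is sharp.

\begin{corollary}\label{cor:growth}
Let $L$ be simple, with a Virasoro grading of finite type. Suppose that every
finitely generated subalgebra has subexponential growth, or that $\Gamma=\Z$
and $\log(1+\dim L^i)=o(|i|)$. Then $L$ occurs in
Theorem~\textup{\ref{thm:main}(b)}.
\end{corollary}

The logarithmic family is exactly what diagonalizability excludes.

\begin{theorem}\label{thm:log}
For even $N\ge2$, the algebra $S^{\log}(1,N)$ is the derived algebra of
$\mathfrak S(t^{-1}(1+\nu))$, and it has codimension one. It is graded by the
degree in $t$ and contains the Virasoro elements
\begin{equation}\label{eq:logvir}
 L_n=-t^n\Bigl((1-\nu)D+\frac nN E\Bigr).
\end{equation}
An algebra in Theorem~\textup{\ref{thm:main}(b)} admits a Virasoro grading of
finite type with diagonalizable $\ad L_0$ if and only if it is not logarithmic.
\end{theorem}

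The nonlogarithmic entries form the list of \cite{CLY}, which is also the
conjectural list in \cite{MMZ}. Thus the $\Z$-graded formulation of the
conjecture in \cite{MMZ} is false as stated, and it becomes true when
$S^{\log}(1,N)$ is added. The formulation with diagonal $L_0$ is unaffected.

Finite type is needed for the list, but not for the control of multiplicities.

\begin{theorem}\label{thm:bounded}
Let $L$ be a simple Lie superalgebra containing $\Vir$. Suppose that
$L=\bigoplus_{k\in\C}L[k]$ with every $L[k]$ finite-dimensional. If
$L_{\bar0}$ contains no free Lie algebra of rank two, then
$\dim L[k]=\dim L[k']$ whenever $k,k'\ne0$ and $k-k'\in\Z$.
\end{theorem}

Several ingredients come from earlier work. Producing growth from the pairing
of opposite root spaces, and estimating ranks in the coadjoint module, are
methods of Kac \cite{Kac68} and Mathieu \cite{MathieuGrowth}. We take the
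rescaling of Verma modules from \cite[Lemma~11.1]{CLY} and the differentiators
from Billig and Futorny \cite{BF}. The passage to linearly compact algebras
follows the strategy of Fattori and Kac \cite{FK}, although we construct the
completion without fields. Changing a twist by a current is the spectral flow
of Schwimmer and Seiberg \cite{SS}; see also \cite{KLP,CLY}.

We claim no novelty for the construction of $S^{\log}(1,N)$. Deformations of
the special algebras are studied in \cite{KvdL}, as discussed in \cite{GLS},
and $1+\nu$ is the density of the conformal algebra $\widetilde S_N$ of
\cite{FK}. The contribution here is its place in the classification. By
contrast, the density $1+\nu$ without the factor $t^{-1}$ gives nothing new
\cite[Proposition~8.9]{CLY}. The nonisomorphism of the two contact forms is
stated in \cite{KvdL}, and Chang and Pianzola \cite{CP} treat the case $N=3$.
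The criterion $B'\in B+\Z$ stated in \cite{GLS,MMZ} omits the inversion of
$t$; the sufficiency of $B'\in\pm B+\Z$ is \cite[Proposition~8.7]{CLY}.

\medskip\noindent\textit{Outline of the proof.}
Section~\ref{sec:free} shows that superpolynomial growth of a single coadjoint
rank produces a free subalgebra. Section~\ref{sec:bounded} deduces that, in
the absence of such a subalgebra, highest and lowest Virasoro vectors commute,
and then that the multiplicities are bounded. Section~\ref{sec:completion}
embeds $L$ densely in a simple linearly compact Lie superalgebra.
Section~\ref{sec:forms} recovers $L$ from this completion and one monodromy
automorphism, which is then put in normal form. Section~\ref{sec:iso} shows
that the normal form is an isomorphism invariant and completes the proofs.

\section{Coadjoint ranks and free subalgebras}\label{sec:free}
Let $L$ have a Virasoro grading. The operator $\ad L_0$ preserves each
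$L^\gamma$, so we may replace $\Gamma$ by $\Gamma\times\C$ and $L^\gamma$ by
the spaces $L^\gamma\cap L[k]$. There is then a homomorphism $k:\Gamma\to\C$
with $L^\gamma\subseteq L[k(\gamma)]$. We call such a grading \emph{refined}.
Finite type is not used before Corollary~\ref{cor:cuspidal}.

For $\lambda\in L^*$, put $\omega_\lambda(x,y)=\lambda([x,y])$, and let
$\rk(\lambda;X,Y)$ be the rank of this form on $X\times Y$. The coadjoint
action satisfies
\begin{equation}\label{eq:coadjoint}
 \omega_{g\lambda}(x,y)=\pm\omega_\lambda([g,x],y)\pm\omega_\lambda(x,[g,y]),
\end{equation}
with signs depending only on parities. For a subspace $\F\subseteq L$, let
$\F_n$ be the span of the brackets of at most $n$ elements of $\F$.

Given a sequence $n_j\to\infty$, call a sequence $r_j\ge0$ \emph{small} if
$r_j\le n_j^C$ for some $C$ and all large $j$. Call it \emph{large} if
$\log(1+r_j)/\log n_j\to\infty$. Every sequence is small or large along a
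subsequence.

\begin{proposition}\label{prop:free}
Let $L$ be simple, with a refined Virasoro grading. Let $\mu$ be a functional
supported on one component, and let $\F$ be finite-dimensional. Suppose that
there are $n_j\to\infty$ and $\gamma_j\in\Gamma$ such that
$|k(\gamma_j)|\to\infty$ and $\rk(\mu;\F_{n_j}\cap L^{\gamma_j},\F_{n_j})$ is
large. Then alternative \textup{(a)} of Theorem~\textup{\ref{thm:main}} holds.
\end{proposition}

\subsection{Root spaces}
Let $\h$ be a Cartan subalgebra of the finite-dimensional Lie algebra
$\mathfrak l=L^0_{\bar0}$. Parity and generalized $\h$-weights give a finer
grading $L=\bigoplus_aL(a)$, where
$a=(\gamma,\alpha,p)\in\Gamma\times\h^*\times\Z/2\Z$ and $L(0)=\h$. We identify
$\h^*$ with the functionals supported on $L(0)$. For $h\in\h$, the operator
$h^\circ$ equal to $\ad h-\alpha(h)$ on $L(\gamma,\alpha,p)$ is a derivation.
Let $\n$ be the nonunital associative algebra generated by the $h^\circ$. By
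Engel's theorem it acts nilpotently on each $L(a)$.

\begin{lemma}\label{lem:roots}
Let $\F$ be a finite sum of components $L(a)$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item If $L(\gamma,\alpha,p)\ne0$ and $k(\gamma)\ne0$, then $\alpha\ne0$.
\item The number of degrees occurring in $\F_n$, and $\dim U(\h)x$ for
homogeneous $x\in\F_n$, are bounded by a polynomial in $n$.
\item Let $L$ be simple and let $\mu$ be supported on one $L(a_0)$. After
enlarging $\F$, there are constants $C,q$ and a finite set $\Phi$ of degrees
such that, for all $a$, $n$, and nonzero $\lambda\in\h^*$,
\[
 \rk(\mu;\F_n(a),\F_n)\le
 C\max_{f\in\Phi}\rk\bigl(\lambda;\F_{n+q}(a+f),\F_{n+q}(-a-f)\bigr).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Suppose that a simple $\mathfrak l$-subquotient $M$ of $L^\gamma$ has the
$\h$-weight $0$. The radical $\mathfrak r$ of $\mathfrak l$ acts on $M$ by a
character. This character vanishes on $\h\cap\mathfrak r$ and on
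$[\h,\mathfrak r]$, which together span $\mathfrak r$. Thus $M$ is a module
over $\mathfrak l/\mathfrak r$, and $L_0$ has trace zero on it. Hence
$k(\gamma)=0$.

(2) The first bound is clear. If $\n^c\F=0$, the Leibniz rule gives
$\n^{cn}\F_n=0$. The map $h\mapsto h^\circ$ is a representation of $\h$, so
the PBW theorem gives the second bound.

(3) The annihilator of a graded submodule of $\bigoplus_aL(a)^*$ is an ideal.
This module therefore has no nonzero proper graded submodule, and the
degree-zero part of $U(L)$ acts irreducibly on $\h^*$. By Burnside's theorem
it induces every endomorphism of $\h^*$. Hence, for a basis $h_i$ of $\h$,
there are homogeneous $u_i\in U(L)$ with $u_i\lambda=\lambda(h_i)\mu$ for all
$\lambda\in\h^*$. Write the $u_i$ as sums of words of length at most $q$ in
homogeneous elements, and enlarge $\F$ to contain these elements. Choose $i$
with $\lambda(h_i)\ne0$ and apply \eqref{eq:coadjoint} repeatedly. This
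expresses $\omega_\mu(x,y)$ as a linear combination of the forms
$\omega_\lambda(u'x,u''y)$, where $u',u''$ range over a fixed finite set of
subwords. Subadditivity of rank gives the inequality.
\end{proof}

\subsection{Cycles of roots}
\begin{lemma}\label{lem:cycle}
Let a Lie superalgebra contain an even abelian subalgebra $\mathfrak t$ and
elements $e_{ia},f_{ia}$, where $i\in\Z/s\Z$ and $1\le a\le4$, whose parity
depends only on $i$. Suppose that $e_{ia}$ and $f_{ia}$ have
$\mathfrak t$-weights $\alpha_i$ and $-\alpha_i$, and that
\[
 [e_{ia},f_{lb}]=\delta_{il}\delta_{ab}h_i,\qquad h_i\in\mathfrak t,\qquad
 \alpha_l(h_i)=\delta_{l,i+1}.
\]
Then there are even Lie monomials $X_1,X_2$ in the $e_{ia}$ and $Y_1,Y_2$ in
the $f_{ia}$, each containing every index $i$ twice, with the following
property. For every nonzero homogeneous Lie polynomial $Q$ of degree $r$, some
$\ad Y_{a_1}\cdots\ad Y_{a_r}Q(X_1,X_2)$ is a nonzero element of $\mathfrak t$.
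\end{lemma}
\begin{proof}
Let $e,f$ and $e',f'$ be two pairs with weights $\pm\alpha$, $\pm\alpha'$ and
brackets $h,h'$, and suppose that $[e,f']=[e',f]=0$. The Jacobi identity gives
\begin{equation}\label{eq:merge}
 [[e,e'],[f,f']]=(-1)^{p(e)p(e')}\bigl(\alpha'(h)h'+\alpha(h')h\bigr).
\end{equation}
If $s\ge2$, replace the pairs with $i=1,2$ by $[e_{1a},e_{2a}]$ and
$[f_{1a},f_{2a}]$. Their bracket is $\pm h_2$ if $s\ge3$, and $\pm(h_1+h_2)$
if $s=2$. After rescaling, the hypotheses hold with $s-1$ in place of $s$. We
thus reach $s=1$. Now take $X_1=[e_{11},e_{12}]$ and $X_2=[e_{13},e_{14}]$,
and define $Y_1,Y_2$ similarly. These elements are even. By \eqref{eq:merge},
after rescaling they satisfy
\[
 [X_a,Y_b]=\delta_{ab}H,\qquad [H,X_a]=X_a,\qquad [H,Y_a]=-Y_a,
 \qquad 0\ne H\in\mathfrak t.
\]

Consider the contragredient Lie algebra of the $2\times2$ matrix with all
entries equal to $1$. For a symmetrizable matrix, the relations among the
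positive generators are generated in nonsimple degrees $\beta$ with
$(\beta|\beta)=2(\rho|\beta)$ \cite[Proposition~9.11]{KacBook}. Here, in
height $r$, this equation reads $r^2=r$. The positive part is therefore free.
No nonzero element of the positive part commutes with both negative generators
\cite[Lemma~1.5]{KacBook}. Hence $r-1$ suitable lowering operators carry $Q$
to a nonzero linear combination of the two generators. The same calculation
holds for $X_a,Y_a$, and one more lowering operator gives a nonzero multiple
of $H$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:free}}
We pass to subsequences freely. Replace $\mu$ by one of its components for the
finer grading, and enlarge $\F$ as in Lemma~\ref{lem:roots}. By part (2) of
that lemma, there are degrees $a_j$ lying over $\gamma_j$ for which
$\rk(\mu;\F_{n_j}(a_j),\F_{n_j})$ is large. For $f\in\Phi$, put
\[
 \mathcal X_f=\F_{n_j+q}(a_j+f),\qquad \mathcal Y_f=\F_{n_j+q}(-a_j-f),
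\]
and let $\alpha_f$ be the $\h^*$-component of $a_j+f$. These objects depend on
$j$. Discard those $f$ for which $\mathcal X_f=0$. By part (1), the remaining
$\alpha_f$ are nonzero for large $j$.

We may assume that each sequence $\rk(\alpha_g;\mathcal X_f,\mathcal Y_f)$ is
small or large. Draw an arrow $f\to g$ when it is large. Part (3), applied to
$\lambda=\alpha_g$, shows that every vertex receives an arrow. Choose a
shortest directed cycle, possibly a loop, and label its vertices by
$i\in\Z/s\Z$. By minimality, $\rk(\alpha_l;\mathcal X_i,\mathcal Y_i)$ is large
for $l=i+1$ and small for every other vertex $l$ of the cycle. Put
$U=U(\h)$ and $\mathfrak k=\bigcap_i\ker\alpha_i$.

For large $j$ we construct $x_{ia}\in\mathcal X_i$ and
$y_{ia}\in\mathcal Y_i$, $1\le a\le4$, such that
\begin{gather}
 [Ux_{ia},Uy_{lb}]=0\quad\text{if }(i,a)\ne(l,b),\qquad
 \alpha_l([x_{ia},y_{ia}])=\delta_{l,i+1},\label{eq:pairs1}\\
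 [\n x_{ia},Uy_{ia}]+[Ux_{ia},\n y_{ia}]\subseteq\mathfrak k.\label{eq:pairs2}
\end{gather}
The pairs are chosen one at a time. Let $\mathcal X'\subseteq\mathcal X_i$
consist of the $x$ that commute with $Uy$ for every previously chosen $y$, and
that satisfy $\alpha_l([x,\mathcal Y_i])=0$ for $l\ne i+1$. Let
$\mathcal Y'\subseteq\mathcal Y_i$ consist of the elements that commute with
$Ux$ for every previously chosen $x$. Both are $\h$-submodules. The brackets
in question lie in the finitely many spaces $L(f-g)$, $f,g\in\Phi$. By
Lemma~\ref{lem:roots}(2), the codimensions of $\mathcal X'$ and $\mathcal Y'$
are therefore small, with a bound independent of the previous choices. Hence
the $\h$-invariant form $b=\omega_{\alpha_{i+1}}$ is nonzero on
$\mathcal X'\times\mathcal Y'$. Choose $x_{ia}\in\mathcal X'$ whose class
modulo the left kernel of $b$ is nonzero and is killed by $\n$. Then choose
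$y_{ia}\in\mathcal Y'$ with $b(x_{ia},y_{ia})=1$. Since
$b(h^\circ x,y)=-b(x,h^\circ y)$, both \eqref{eq:pairs1} and
\eqref{eq:pairs2} hold.

Form the local Lie superalgebra
\[
 \mathcal A=\Bigl(\bigoplus_{i,a}Uy_{ia}\Bigr)\oplus\h\oplus
 \Bigl(\bigoplus_{i,a}Ux_{ia}\Bigr),
\]
using external direct sums and the brackets of $L$. By \eqref{eq:pairs2}, the
subspaces $\n y_{ia}$, $\mathfrak k$, and $\n x_{ia}$ span a local ideal. The
quotient $\overline{\mathcal A}$ satisfies the hypotheses of
Lemma~\ref{lem:cycle}, with $\mathfrak t=\h/\mathfrak k$.

The maximal graded Lie superalgebra with local part $\mathcal A$
\cite[\S1.2]{Kac77} has degree-zero part $\h$. It maps to $L$ by a homomorphism
that is the identity on $\h$, and it maps onto the maximal algebra with local
part $\overline{\mathcal A}$. Lift the monomials of Lemma~\ref{lem:cycle} to
it. Each element $\ad Y_{a_1}\cdots\ad Y_{a_r}Q(X_1,X_2)$ supplied by the
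lemma lies in $\h\setminus\mathfrak k$, so it is nonzero in $L$. Thus no
nonzero homogeneous Lie polynomial vanishes on the images of $X_1,X_2$ in $L$.
These images have the same degree, and their $\h$-weight $2\sum_i\alpha_i$ is
nonzero. Hence they generate a free Lie algebra.\qed

\section{Boundedness of the weight multiplicities}\label{sec:bounded}
\subsection{String modules}
A \emph{string module} is a $\Vir$-module
$M=\bigoplus_{j\in\beta+\Z}M[j]$ with finite-dimensional $M[j]$. It is
\emph{bounded} if these dimensions are bounded. Conditions such as $j\gg0$
refer to the real part. The nilpotent part $J$ of $L_0$ commutes with $\Vir$,
so it vanishes on simple subquotients. By Mathieu's theorem \cite{MathieuHC},
each simple subquotient is a highest-weight module, a lowest-weight module, or
a nontrivial simple module of the intermediate series. The last kind is a
quotient of a tensor module
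\begin{equation}\label{eq:tensor}
 T=t^\beta A,\qquad (fD)g=fD(g)+aD(f)g,\qquad a\ne1,
\end{equation}
by a submodule of dimension at most one. Here $\Vir$ is identified with $AD$
by $L_n=-t^nD$.

Define submodules
\[
 M^+=\{x:L_nx=0\text{ for }n\gg0\},\qquad M^-=\{x:L_nx=0\text{ for }n\ll0\}.
\]
For $m\ge1$, the elements $\ell_n=L_{mn}/m$ span a copy $\Vir^{(m)}$ of
$\Vir$. The \emph{differentiators} of order $q$ are the elements
$\sum_{i=0}^q(-1)^i\binom qiL_{p-i}L_{s+i}$ of $U(\Vir)$. Modulo their span,
$p\mapsto L_pL_{s-p}$ is a polynomial of degree less than $q$, so it can be
interpolated from any $q$ of its values.

\begin{lemma}\label{lem:strings}
Let $M$ be a string module.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item If $0<24|j|<m$, the highest- and lowest-weight Verma modules of
$\Vir^{(m)}$ with extremal $L_0$-eigenvalue $-j$ are simple.
\item $M^+[j]=0$ for $j\gg0$, and $M^-[j]=0$ for $j\ll0$.
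\item $M/(M^++M^-)$ is bounded.
\item If $M$ is bounded, it has finite length, and its composition factors are
trivial or of the intermediate series. The dimension of $M[j]$ is the same for
all nonzero $j\in\beta+\Z$. All differentiators of some order annihilate $M$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) At central charge zero, the Kac determinant formula shows that a Verma
module of weight $h$ is simple unless $24h=(3r-2s)^2-1$ for some integers
$r,s$ \cite[Lecture~8]{KR}. Apply this with $|h|=|j|/m$.

(2) Let $0\ne x\in M^+[j]$ with $j\ne0$, and let $S$ be a simple quotient of
$U(\Vir)x$. By \eqref{eq:tensor}, $S$ is not of the intermediate series. It is
not of lowest weight, since $L_n$ and $L_{-n}$ would then both kill the image
of $x$ for large $n$. So $S$ has a highest vector, of nonzero weight
$j'\in j+\Z_{\ge0}$. The operator $L_nL_{-n}$ acts on this vector by $-2nj'$,
so every lower weight in $\beta+\Z$ occurs in $S$. If $j$ could be arbitrarily
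large, infinitely many nonisomorphic simple subquotients would contribute to
one weight space of $M$. The second assertion follows from the automorphism
$L_n\mapsto-L_{-n}$.

(3) For $j\gg0$, put $p=\lfloor\operatorname{Re}j\rfloor$. The subalgebra
generated by $L_{-p}$ and $L_{-p-1}$ contains $L_{-n}$ for all large $n$. So
the common kernel of these two operators on $M[j]$ lies in $M^-$. Its
codimension is at most $\dim M[j-p]+\dim M[j-p-1]$, which does not depend on
$j$. The case $j\ll0$ is symmetric.

(4) By (1), nontrivial highest- and lowest-weight modules are unbounded. Each
remaining simple module either is trivial or has multiplicity one at every
nonzero weight of the coset. This gives the first two assertions.
Differentiators of order three kill these simple modules, and each
differentiator of order $4q$ is a linear combination of products of two
differentiators of order $q\ge2$ \cite[Lemma~3.2 and Theorem~3.3]{BF}.
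Induction on the length gives the last assertion.
\end{proof}

\subsection{Brackets of highest and lowest vectors}
In the rest of this section $L$ is simple, has a refined Virasoro grading, and
does not satisfy alternative (a). It is the direct sum of its \emph{strings}
$\bigoplus_nL^{\gamma+n\delta}$, and $J$ is a derivation of $L$.

\begin{lemma}\label{lem:commute}
Let $v\in L^+$ and $w\in L^-$ be homogeneous of nonzero weights, with $Jv=0$.
Then $[v,w]=0$.
\end{lemma}
\begin{proof}
Suppose not. Replacing $w$ by some $J^iw$, we may assume that $[v,w]\ne0$ and
$[v,Jw]=0$. Take $m$ large, and let $V$ and $W$ be the
$\Vir^{(m)}$-submodules generated by $v$ and $w$. By
Lemma~\ref{lem:strings}(1), $V$ and $\overline W=W/JW$ are simple Verma
modules. The module $V\otimes W$ is generated by $v\otimes\C[J]w$: apply first
the $\ell_n$ with $n>0$, which kill $v$, and then those with $n<0$. Hence
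$[V,W]$ is generated by $[v,w]$, and $[V,JW]=J[V,W]=0$.

Let $S$ be a simple quotient of $[V,W]$. We obtain an equivariant pairing
$V\otimes\overline W\to S$ that is nonzero on $v\otimes w$. The argument below
is symmetric in $V$ and $\overline W$, so we may assume that $S$ is of highest
weight or of the intermediate series.

Write $S'$ and $\overline W{}'$ for the graded duals. Choose a homogeneous
$\lambda\in S'$ that is nonzero on the class of $[v,w]$. The homomorphism
\[
 S'\otimes V\longrightarrow\overline W{}',\qquad
 \mu\otimes x\longmapsto\omega_\mu(x,\cdot\,),
\]
sends $\lambda\otimes v$ to a highest vector of the simple module
$\overline W{}'$. Let $V_l$ be level $l$ of $V$. Let $S'_i$ be the part of
$S'$ obtained from $\lambda$ by lowering operators of total level $i$. Level
$l$ of $\overline W{}'$ has dimension $p(l)$, the partition number, and it
lies in the image of $\sum_{i\le l}S'_i\otimes V_{l-i}$.

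If $S$ is of highest weight, then $S'_i=0$ for large $i$. Otherwise, for large
$i$, the space $S'_i$ lies in $\C\ell_n\lambda'$, where $\lambda'\in S'$ is a
fixed vector of nonzero weight and $|n|\le i+C$. In both cases
\eqref{eq:coadjoint} gives a finite set $\Sigma$ of homogeneous elements of
$S'$ and a constant $C$ such that
\[
 p(l)\le C(l+1)\max\{\rk(\mu;V_i,W):\mu\in\Sigma,\ i\le2l+C\}.
\]
Thus $\rk(\mu;V_l,W)$ is not polynomially bounded for some $\mu\in\Sigma$.

Pull $\mu$ back to $[V,W]$, and extend it to a functional supported on one
component of $L$. Let $\F$ be spanned by $v$, $\C[J]w$, $\ell_{\pm1}$, and
$\ell_{\pm2}$. The space $V_l$, and the level of $W$ that $\omega_\mu$ pairs
with it, lie in $\F_{l+C'}$ for a constant $C'$. The weight of $V_l$ tends to
infinity in absolute value. Proposition~\ref{prop:free} now gives alternative
(a), a contradiction.
\end{proof}

\subsection{The exclusion of unbounded strings}
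\begin{proposition}\label{prop:bounded}
Every string of $L$ is bounded.
\end{proposition}
\begin{proof}
Suppose not. By Lemma~\ref{lem:strings}(3) and symmetry, there is a nonzero
homogeneous $v\in L^+$ of weight $c\ne0$. We may assume that $Jv=0$. The
operator $\phi=\ad v$ commutes with $L_n$ for all $n$ beyond some $n_0\ge1$,
and $\phi L_0=(L_0+c)\phi$. By Lemma~\ref{lem:commute}, it kills every
element of $L^-$ of nonzero weight.

Fix a string $M$, and let $M'$ be the string containing $\phi M$. By
Lemma~\ref{lem:strings}, there is an order $q$ with the following property.
If $\Omega$ is a homogeneous combination of differentiators of order $q$, and
$y$ is homogeneous in $M$ or $M'$, then
\begin{equation}\label{eq:omega}
 \Omega y\in L^-\quad\text{whenever the weight of $\Omega y$ is sufficiently large.}
\end{equation}

We first show that
\begin{equation}\label{eq:restricted}
 \phi L_sy=0\qquad\text{for each homogeneous $y\in M$ and all $s\gg0$.}
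\end{equation}
By interpolation, there are scalars $c_p$ such that
$\Theta=L_0L_s-\sum_{p=n_0+1}^{n_0+q}c_pL_pL_{s-p}$ is a combination of
differentiators of order $q$. For $s\gg0$, \eqref{eq:omega} gives
\[
 0=\phi\Theta y=\Theta\phi y+c\,\phi L_sy,\qquad \Theta\phi y\in L^-.
\]
Hence $z=\phi L_sy$ lies in $L^-$, and it has nonzero weight. Suppose that
$z\ne0$. A suitable $z'=J^iz$ is a nonzero $L_0$-eigenvector, and for large
$m$ it generates a Verma module over $\Vir^{(m)}$. Consider
\[
 \Omega=\sum_{i=0}^q(-1)^i\binom qi\ell_{p-i}\ell_{p'+i},\qquad
 p>p'+2q,\quad p'\gg0.
\]
By the PBW theorem, $\Omega z'\ne0$. However, $\Omega$ is a combination of
differentiators of order $q$, because $(t_1-t_2)^q$ divides
$(t_1^m-t_2^m)^q$. It also commutes with $\phi$. So
$\Omega z=\phi\Omega L_sy=0$ by \eqref{eq:omega}, and $\Omega z'=0$. This
contradiction proves \eqref{eq:restricted}.

Now let $j\gg0$ and $p=\lfloor\operatorname{Re}j\rfloor$. Interpolate the two
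products in $2L_0=L_1L_{-1}-L_{-1}L_1$ from the products $L_nL_{-n}$ with
$p\le n<p+q$. Since $L_0$ is invertible on $M[j]$, we obtain
\[
 M[j]=M^-[j]+\sum_{i=0}^{q-1}L_{p+i}M[j-p-i].
\]
The spaces $M[j-p-i]$ are finite-dimensional and do not depend on $j$. By
\eqref{eq:restricted}, $\phi M[j]=0$ for $j\gg0$.

Consider the homogeneous $x\in L$ such that, for every $\gamma$, one has
$[x,L^{\gamma+n\delta}]=0$ for $n\gg0$. By the Jacobi identity they span an
ideal. This ideal contains $v$ and does not contain $L_0$, contrary to
simplicity.
\end{proof}

Call a $\Vir$-module $M$ \emph{cuspidal} if it is a finite direct sum of
bounded string modules. Let $\rk M$ be the number of its nontrivial
composition factors. Equivalently, $\rk M=\sum_j\dim M[j]$, where $j$ runs
through nonzero representatives of $\C/\Z$. A cuspidal module of rank zero is
finite-dimensional.

\begin{corollary}\label{cor:cuspidal}
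If the grading had finite type before refinement, then $L$ is cuspidal.
\end{corollary}
\begin{proof}
Call a string nontrivial if it has a nonzero weight. For the original grading,
a nontrivial string inside $\bigoplus_nL^{\gamma+n\delta}$ meets $L^\gamma$ or
$L^{\gamma+\delta}$, by Lemma~\ref{lem:strings}(4). So the nontrivial strings
are indexed by a finite set $\Sigma$ of refined cosets. An element of a string
outside $\Sigma\cup(\Sigma-\Sigma)$ has weight zero and commutes with every
$L[k]$, $k\ne0$. The subalgebra generated by these $L[k]$ is a nonzero ideal,
so the element is central and vanishes. Hence there are finitely many strings.
\end{proof}

\section{Completion at a point}\label{sec:completion}
Put $\dd=-L_0$, $I=(t-1)A$, and $\Vir_m=I^mD$. For a $\Vir$-module $M$, define
the $\Vir$-submodule
\[
 M^\vee=\{\mu\in M^*:\Vir_m\mu=0\text{ for some }m\}
\]
of the full dual.

\subsection{Functionals supported at a point}
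\begin{lemma}\label{lem:witt}
We have $[\Vir_m,\Vir_{m'}]\supseteq\Vir_{m+m'}$. Every finite-dimensional
$\Vir_m$-module is annihilated by some $\Vir_{m'}$.
\end{lemma}
\begin{proof}
The first assertion follows from
\begin{equation}\label{eq:witt}
 [fD,tgD]-[tfD,gD]=2tfg\,D.
\end{equation}
Let $\mathfrak a$ be an ideal of finite codimension in $\Vir_m$. Choose
$f\ne0$ with $fD,tfD\in\mathfrak a$. By \eqref{eq:witt},
$fI^mD\subseteq\mathfrak a$. Let $(f_0)\ne0$ be the largest ideal of $A$ with
$(f_0)D\subseteq\mathfrak a$. Bracketing with $(t-1)^mD$ shows that
$(t-1)^mD(f_0)\in(f_0)$. Thus $f_0$ has no zero in $\C^\times$ other than $1$.
\end{proof}

\begin{lemma}\label{lem:dual}
Let $M$ be cuspidal of length $l$, and let $m\ge1$. Then
$\dim M/\Vir_mM\le lm$, and $M^\vee$ is a finitely generated
$\C[\dd]$-module of rank at most $\rk M$. If $\Vir M\ne0$, then
$\Vir M^\vee\ne0$.
\end{lemma}
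\begin{proof}
In the module \eqref{eq:tensor}, one has $(fD)(tg)-(tfD)g=(1-a)tfg$. Hence
\[
 I^mT\subseteq\Vir_mT\subseteq I^{m-1}T.
\]
So $T^\vee$ is the free $\C[\dd]$-module generated by evaluation at $t=1$. For
a nontrivial simple quotient $S$ of $T$, the module $S^\vee$ is a nonzero
submodule of $T^\vee$. The functor $M/\Vir_mM$ is right exact and $M^\vee$ is
left exact, which proves the first two assertions.

Since $\Vir$ is perfect, $M_1=\Vir M$ has no trivial simple quotient. If
$M_1\ne0$, there is thus a nonzero functional on $M_1$ that kills some
$\Vir_mM_1$. Any extension $\mu$ of it to $M$ kills $\Vir_{2m}M$, by
Lemma~\ref{lem:witt}, and satisfies $\Vir\mu\ne0$.
\end{proof}

\subsection{The completion and its monodromy}
Let $L$ be a simple Lie superalgebra that contains $\Vir$ and is cuspidal.
Recall that a linearly compact superspace is the full dual of a discrete one.
A simple linearly compact Lie superalgebra $\g$ has a proper open subalgebra
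$\g^0$, which defines the canonical filtration
$\g^j=\{x\in\g^{j-1}:[x,\g]\subseteq\g^{j-1}\}$, with $\g^{-1}=\g$. The
\emph{growth} of $\g$ is $\limsup_j\log\dim(\g/\g^j)/\log j$
\cite[\S2.2]{FK}.

\begin{proposition}\label{prop:completion}
There is a simple $L$-submodule $P\subseteq L^*$, contained in $L^\vee$, such
that $\dim L\mu<\infty$ for all $\mu\in P$. For any such $P$, the space
$\g=P^*$ is a simple linearly compact Lie superalgebra of growth at most one,
and $L$ is a dense subalgebra.
\end{proposition}
\begin{proof}
Let $P_0=\{\mu\in L^\vee:\dim L\mu<\infty\}$. If $\mu\in P_0$ is killed by
$\Vir_m$, then $L\mu$ is a finite-dimensional $\Vir_m$-module. It lies in
$L^\vee$ by Lemma~\ref{lem:witt}. Also $L(x\mu)\subseteq L\mu+xL\mu$ for
homogeneous $x$. Thus $P_0$ is an $L$-submodule of $L^*$.

We claim that $\Vir L^\vee\subseteq P_0$. Let $\Vir_m\mu=0$, and define
$\phi:L\to L^*$ by $\phi(y)=y\mu$. This map commutes with $\Vir_m$. Choose $q$
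such that the differentiators of order $q$ kill $L$, and hence also $L^*$. On
both modules, the map $f\otimes g\mapsto(fD)(gD)$ kills the ideal
$(t_1-t_2)^q$ of $A\otimes A$. The binomial theorem gives
\[
 A\otimes I^{2m+q}\subseteq I^m\otimes I^m+(t_1-t_2)^q(A\otimes A).
\]
Therefore $\phi$ commutes with $XY$ for $X\in\Vir$ and $Y\in\Vir_{2m+q}$. It
also commutes with $Y$, so $[X,\phi]Y=0$. Now $[X,\phi](y)=y(X\mu)$. This map
factors through the finite-dimensional space $L/\Vir_{2m+q}L$, which proves
the claim. By Lemma~\ref{lem:dual}, $P_0\ne0$.

Let $P_1\subseteq P_0$ be a nonzero $L$-submodule of minimal $\C[\dd]$-rank.
Each of its nonzero submodules has finite codimension, and so contains $LP_1$.
Since $L$ is perfect, $LP_1\ne0$. Thus $P=LP_1$ is simple.

For $\mu\in P$, the form $\omega_\mu$ belongs to $P\otimes P$. The bracket of
$L$ therefore extends continuously to $\g=P^*$. The map $L\to\g$ has dense
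image, and it is injective because $L$ is simple. Closed ideals of $\g$
correspond to submodules of $P$, so $\g$ is simple.

The annihilator of $\g^1$ in $P$ is finite-dimensional, so some $\Vir_m$ kills
it. Hence $\Vir_m\subseteq[\Vir_m,\Vir]\subseteq\g^1$. By
Lemma~\ref{lem:witt}, $\Vir_{mj}\subseteq\g^j$, and therefore
$\Vir_{m(j+1)}L\subseteq\g^j$. Density and Lemma~\ref{lem:dual} give
$\dim\g/\g^j=O(j)$.
\end{proof}

\begin{proposition}\label{prop:monodromy}
There are an integer $r\ge1$ and a continuous automorphism $\sigma$ of $\g$
such that
\[
 \sigma|_L=e^{2\pi ir\ad\dd},\qquad
 r\cdot\operatorname{rank}_{\C[\dd]}P\le\rk L.
\]
\end{proposition}
\begin{proof}
The automorphism $\theta=e^{2\pi i\ad\dd}$ of $L$ fixes $\Vir$ pointwise. It
therefore permutes the simple submodules of $P_0$ and preserves their ranks,
which are positive. Distinct simple submodules have direct sum. Indeed, if
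$P'\subseteq P^{(1)}\oplus\cdots\oplus P^{(l)}$ is simple, its annihilator is a
maximal closed ideal in the product of the simple algebras $(P^{(i)})^*$, so
$P'$ is one of the $P^{(i)}$. By Lemma~\ref{lem:dual}, the orbit of $P$ has
finite length $r$, and the inequality holds. Since $\theta^r$ preserves $P$,
it extends continuously to $\g$.
\end{proof}

\section{Twisted forms}\label{sec:forms}
\subsection{The linearly compact algebras of growth one}
By Kac's classification \cite{Kac98}, in the form of \cite[Theorem~2.11]{FK},
the algebra $\g$ is one of the pairwise nonisomorphic algebras
\[
 \widehat W_N\ (N\ge0,\ N\ne1),\qquad \widehat S_N\ (N\ge2),\qquad
 \widehat K_N\ (N\ge1),\qquad \widehat E.
\]
Here we use $\widehat K_0=\widehat W_0$ and $\widehat W_1\simeq\widehat K_2$.
The algebra $\widehat W_N$ consists of all continuous derivations of
$\C[[x]]\otimes\Lambda(\xi_1,\ldots,\xi_N)$. The algebra $\widehat S_N$ is the
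derived algebra of the divergence-free fields, in which it has complement
$\C\nu\dd_x$. The algebra $\widehat K_N$ preserves $dx-\sum\xi_id\xi_i$ up to
a factor, and $\widehat E\subset\widehat K_6$ is the exceptional algebra
$E(1,6)$.

Put $\deg\xi_i=1$ and $\deg x=d$, where $d=1$ for $\widehat W_N$ and for
$\widehat S_N$ with $N>2$, and $d=2$ otherwise. Write
$\g=\prod_{j\ge-d}\g_j$ and $\g_{(j)}=\prod_{i\ge j}\g_i$. Automorphisms and
derivations of $\g$ are taken to be continuous. We use three known facts.
\begin{enumerate}[label=\textup{(F\arabic*)}]
\item The even part of $\bigoplus_{j<0}\g_j$ is $\C\dd_x$. The operator
$\ad\dd_x$ is surjective, with kernel of finite dimension $\rho$. Indeed, $\g$
is the annihilation algebra of $W_N$, $S_{N,0}$, $K_N$, or $CK_6$, with
translation $-\ad\dd_x$ \cite[\S3.2]{FK}.
\item Automorphisms preserve every $\g_{(j)}$, and
$\Aut\g=\mathcal U\rtimes G$, where $\mathcal U$ is prounipotent and $G$
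preserves the grading. Moreover $G=\C^\times H$, where $\C^\times$ acts through
the grading and $H$ is the stabilizer of $\dd_x$. The group $H$ is $\GL_N$ for
$\widehat W_N$ and for $\widehat S_N$ with $N>2$. It is
$\SO_4=(\SL_2\times\SL_2)/\{\pm1\}$ for $\widehat S_2$, $\OO_N$ for
$\widehat K_N$, and $\SO_6$ for $\widehat E$
\cite[Proposition~2.1, \S\S3--4, Table~1]{CKAut}.
\item $\Der\g=\g\oplus\out$, where $\out=0$ unless $\g=\widehat S_N$. For $N>2$
one has $\out=\C E\oplus\C\nu\dd_x$. For $N=2$, the space
$\out\simeq\mathfrak{sl}_2$ is the second factor of $\operatorname{Lie}H$, and
it contains $E$ and $\nu\dd_x$ \cite[Proposition~1.8]{CKPrim}. In particular,
$\out$ is $G$-stable, has nonnegative degrees, and commutes with $\dd_x$.
\end{enumerate}

\subsection{The algebra of a monodromy}
Call an even derivation $\dd$ of $\g$ \emph{regular} if its component of degree
$-d$ is nonzero. If $\sigma\in\Aut\g$ commutes with a regular $\dd$, put
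\[
 \LL(\dd,\sigma)=\{y\in\g:\dim\C[\dd]y<\infty,\ e^{2\pi i\dd}y=\sigma y\}.
\]
This is a subalgebra. The automorphism $\sigma$ is locally finite on the
continuous dual $P$ of $\g$. It therefore has a Jordan decomposition
$\sigma=\sigma_se^{2\pi i\mathsf n}$. Here $\sigma_s$ is an automorphism and
$\mathsf n$ is a filtration-preserving derivation, nilpotent on each
$\g/\g_{(j)}$. Both commute with $\dd$.

\begin{lemma}\label{lem:twist}
Let $\dd$ be regular and commute with $\sigma$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $P$ is a free $\C[\dd]$-module of rank $\rho$.
\item If $h$ is an even filtration-preserving derivation commuting with $\dd$
and $\sigma$, then $\LL(\dd,\sigma e^{2\pi ih})=\LL(\dd-h,\sigma)$.
\item Let $\LL_k$ be the generalized $k$-eigenspace of $\dd$ in
$\LL(\dd,\sigma)$. Then $\dim\LL_k$ depends only on $k+\Z$, the sum of these
dimensions over $\C/\Z$ is $\rho$, and $\sum_{k\ne0}\LL_k$ is dense in $\g$.
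\end{enumerate}
\end{lemma}
\begin{proof}
(1) On the associated graded space of $P$, the operator $\dd$ acts as a
nonzero multiple of $\dd_x$. By (F1) this operator is injective, with cokernel
of dimension $\rho$. Lifts of a homogeneous basis of the cokernel form a free
basis of $P$.

(2) By (1), every $\ker(\dd-k)^j$ is finite-dimensional, and it is
$h$-stable. So $\dd$-finite vectors are $(\dd-h)$-finite. The converse holds
because $\dd-h$ is regular. On these vectors,
$e^{2\pi i(\dd-h)}=e^{-2\pi ih}e^{2\pi i\dd}$.

(3) By (2), $\LL(\dd,\sigma)=\LL(\dd',\sigma_s)$ with $\dd'=\dd-\mathsf n$.
Since $e^{2\pi i\dd'}$ is diagonalizable on this algebra, so is $\dd'$.
Decompose $\g=\bigoplus_c\g^{[c]}$ into eigenspaces of $\sigma_s$. Their duals
$P^{[c]}$ are free $\C[\dd']$-modules of total rank $\rho$. For
$c=e^{2\pi ik}$, the space $\LL_k=\ker(\dd'-k)\cap\g^{[c]}$ is dual to
$P^{[c]}/(\dd'-k)P^{[c]}$. This gives the dimensions. Density follows because
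no nonzero element of $P^{[c]}$ is divisible by infinitely many $\dd'-k$.
\end{proof}

\subsection{Normal forms}
Let $\tau_b$ be the coordinate change multiplying $\xi_N$ by $e^{2\pi ib}$. We
call the following automorphisms \emph{standard}. The table also lists the
algebras that they will produce.
\[
\begin{array}{c|c|c}
 \g&\sigma&\LL(\dd_x,\sigma)^\circ\\ \hline
 \widehat W_N&1&W(1,N)\\
 \widehat K_N&\tau_{\epsilon/2}&K^\epsilon(1,N)\\
 \widehat E&1&CK(6)\\
 \widehat S_N&\tau_b&S'_{b-1}(1,N)\\
 \widehat S_N,\ N\text{ even}&\exp(-2\pi i\ad\nu\dd_x)&S^{\log}(1,N)
\end{array}
\]

\begin{proposition}\label{prop:normal}
Let $\dd$ be a regular inner derivation commuting with $\sigma$. An
automorphism of $\g$ carries $\LL(\dd,\sigma)$ onto $\LL(\dd_x,\sigma_0)$ for a
standard $\sigma_0$. If $\sigma$ is semisimple, the last row of the table is
not needed.
\end{proposition}
\begin{proof}
We begin with an equivariant version of \cite[Proposition~2.13]{FK}. Let
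$\tau\in G$ be semisimple and commute with
\[
 \dd'=c\dd_x+y+z,\qquad c\ne0,\quad y\in\g_{(1-d)},\quad z\in\out.
\]
Then $\tau$ fixes $\dd_x$, $z$, and each homogeneous component of $y$. Let
$y_j$ be the lowest such component. By (F1) and semisimplicity, there is an
even $\tau$-fixed $u\in\g_{j+d}$ with $[c\dd_x,u]=y_j$. Since $j+d\ge1$,
conjugation by $e^{\ad u}$ is defined. It removes $y_j$ and changes only higher
components of $y$. The infinite product of these conjugations converges. Thus
an automorphism commuting with $\tau$ carries $\dd'$ to $c\dd_x+z$. We call
this \emph{straightening}.

By Lemma~\ref{lem:twist}(2), $\LL(\dd,\sigma)=\LL(\dd-\mathsf n,\sigma_s)$. A
semisimple element of $\mathcal U\rtimes G$ is conjugate into $G$, by the
conjugacy of Levi subgroups applied in the successive algebraic quotients.
After this conjugation, straightening, and a rescaling by $\C^\times$, the
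algebra becomes $\LL(\dd_x+z,\sigma_s)$, where $\sigma_s\in H$ fixes
$z\in\out$.

Since $\dd$ is inner, $z$ is conjugate to the outer class of $-\mathsf n$. It
is therefore even and acts nilpotently on $\out$, and it vanishes if $\sigma$
is semisimple. By (F3), either $z=0$, or $\g=\widehat S_N$ with $N$ even and
$z$ is $H$-conjugate to $\nu\dd_x$. In the latter case we take $z=\nu\dd_x$.

After a conjugation in $H$ that fixes $z$, we can write
$\sigma_s=\tau e^{2\pi i\ad h}$, where $h\in\g_0$ commutes with $\dd_x$, $z$,
and $\tau$. The cases are as follows.

For $\widehat W_N$ and $\widehat E$, the group $H$ is connected and its Lie
algebra lies in $\g_0$, so we take $\tau=1$. The same choice works for
$\widehat K_N$ when $\det\sigma_s=1$. If $\det\sigma_s=-1$, the
$(-1)$-eigenspace is nonzero and nondegenerate, and we may assume that it
contains $\xi_N$. Then $\tau_{1/2}\sigma_s$ is semisimple in $\SO_{N-1}$, and
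we take $\tau=\tau_{1/2}$.

For $\widehat S_N$, the diagonal coordinate changes form a maximal torus of
$H$, also when $N=2$. If $z=0$, we take $\tau=\tau_b$ for a suitable $b$ and
$h\in\mathfrak{sl}_N$. If $z=\nu\dd_x$, the semisimple elements of $H$ fixing
$z$ lie in the coordinate subgroup $\SL_N$, and we take $\tau=1$.

Lemma~\ref{lem:twist}(2) now gives $\LL(\dd_x+z-h,\tau)$, and a second
straightening gives $\LL(\dd_x+z,\tau)$. By the same lemma, this is
$\LL(\dd_x,\tau e^{-2\pi i\ad z})$, whose automorphism is standard.
\end{proof}

\subsection{The standard algebras}
An even field $X\in\g$ induces a derivation $\pi(X)$ of $\C[[x]]$, called its
\emph{symbol}. By (F1), $X\in\g_{(0)}$ if and only if $\pi(X)$ vanishes at
$x=0$. For $\widehat W_N$, $\widehat S_N$, and $\widehat K_N$, put
\begin{equation}\label{eq:stdvir}
 L_n=-e^{nx}(\dd_x+\kappa nE),\qquad \kappa=0,\ \frac1N,\ \frac12,
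 \text{ respectively}.
\end{equation}
For $\widehat E$, take instead the modes with coefficients $e^{nx}$ of the
Virasoro element of $CK_6$. In every case we obtain a copy of $\Vir$ in $\g$,
with $L_0=-\dd_x$ and $\pi(L_n)=-e^{nx}\dd_x$. The fields \eqref{eq:stdvir} are
fixed by $\tau_b$. For $\kappa=1/N$ they commute with $\nu\dd_x$, because
$E(\nu)=N\nu$ and $\nu E=0$. So $\Vir\subseteq\LL(\dd_x,\sigma)$ for every
standard $\sigma$.

\begin{proposition}\label{prop:simple}
Let $\sigma$ be standard and $\LL=\LL(\dd_x,\sigma)$. Then $L=\LL^\circ$
exists, contains $\Vir$, and is dense in $\g$. It is cuspidal of rank $\rho$,
and $P\subseteq L^\vee$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:twist}(3), $\LL$ is cuspidal of rank $\rho$. The subalgebra
$L$ generated by its nonzero weight spaces contains $\Vir$, has finite
codimension, and is dense. The symbols of $\Vir_1$ vanish at $x=0$, so $\Vir_1$
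acts on each $\g/\g_{(j)}$. By Lemma~\ref{lem:witt}, $P\subseteq L^\vee$.

A nonzero ideal $\mathfrak i$ of $L$ is dense in $\g$, because its closure is
an ideal. So $P$ embeds in $\mathfrak i^\vee$, and Lemma~\ref{lem:dual} gives
$\rk\mathfrak i\ge\rho$. Thus $\mathfrak i$ contains every nonzero weight space
of $\LL$, and $\mathfrak i=L$.
\end{proof}

\begin{theorem}\label{thm:exhaustion}
Every simple Lie superalgebra $L\supseteq\Vir$ that is cuspidal is isomorphic
to an algebra in the last column of the table. If $\ad L_0$ is diagonalizable,
the last row is not needed.
\end{theorem}
\begin{proof}
Take $P$, $\g$, $r$, and $\sigma$ from Propositions~\ref{prop:completion}
and~\ref{prop:monodromy}. The element $\dd=-L_0$ is regular. Otherwise it would
be locally finite on $P$, which is infinite-dimensional and finitely generated
over $\C[\dd]$. By construction,
\[
 L\subseteq\LL=\LL(r\dd,\sigma).
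\]
Lemma~\ref{lem:twist}(3), applied to $r\dd$, shows that $\LL$ is a cuspidal
$\Vir$-module of rank $r\rho$. Proposition~\ref{prop:monodromy} gives
$\rk L\ge r\rho$. Hence $\LL/L$ is finite-dimensional, and $L=\LL^\circ$. By
Proposition~\ref{prop:normal}, $L\simeq\LL(\dd_x,\sigma_0)^\circ$ for a
standard $\sigma_0$. If $\ad L_0$ is diagonalizable, then $\sigma$ is
semisimple, because $L$ is dense.

It remains to verify the last column. The $\dd_x$-finite fields are those with
coefficients in $\sum_ke^{kx}\C[x]\otimes\Lambda(\xi)$. The invariants of
$\tau_b^{-1}e^{2\pi i\dd_x}$ in this ring form the Laurent exterior algebra $R$
on
\[
 t=e^x,\qquad \xi_1,\ldots,\xi_{N-1},\qquad \eta=t^b\xi_N.
\]
Therefore $\LL(\dd_x,\tau_b)=\g\cap\Der R$. For $\widehat W_N$ this is
$W(1,N)$. In the new coordinates the volume form is $t^{b-1}$ times the
standard one. So for $\widehat S_N$ we obtain a subalgebra of codimension at
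most one in $\mathfrak S(t^{b-1})$. For $b=\epsilon/2$ the contact form becomes
\eqref{eq:contact}, so for $\widehat K_N$ we obtain $\mathfrak K_\epsilon$.

For the last row, Lemma~\ref{lem:twist}(2) gives the algebra
$\LL((1+\nu)\dd_x,1)$. Use the coordinates $y=(1-\nu)x$ and $\xi$, and put
$t=e^y$. Then $(1+\nu)\dd_x=\dd_y$, and the volume form is
$t^{-1}(1+\nu)\,dt\,d\xi$. We obtain a subalgebra of codimension at most one in
$\mathfrak S(t^{-1}(1+\nu))$.

Finally, the Cheng--Kac algebra is simple and cuspidal, and its completion at
$t=1$ is $\widehat E$ \cite{ChengKac,FK}. The first paragraph applies to this
completion and identifies $CK(6)$ with $\LL(\dd_x,1)^\circ$.
\end{proof}

\section{Isomorphisms and completion of the proof}\label{sec:iso}
\subsection{Invariance of the monodromy}
\begin{proposition}\label{prop:iso}
Let $\sigma$ and $\sigma'$ be standard automorphisms of $\g$ and $\g'$, and
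suppose that $\LL(\dd_x,\sigma)^\circ\simeq\LL(\dd_x,\sigma')^\circ$. Then
$\g=\g'$. Moreover, either $\sigma=\sigma'$, or $\g=\widehat S_N$,
$\sigma=\tau_b$, and $\sigma'=\tau_{-b}$.
\end{proposition}
\begin{proof}
Identify the two algebras with one algebra $L$. It then has two Virasoro
subalgebras $\Vir$ and $\Vir'$, with $\dd=-L_0$ and $\dd'=-L'_0$. It also has
two simple submodules $P,P'\subseteq L^*$, the continuous duals of $\g$ and
$\g'$.

Since $\sigma$ does not change symbols, the symbol map of $\g$ sends
$L_{\bar0}$ onto $AD$, where $t=e^x$. The element $\pi(\dd')$ is locally finite
on $AD$, so it is a multiple of $D$. It is nonzero, because $\dd'$ has
finite-dimensional generalized eigenspaces on $L$. The Virasoro relations now
give
\[
 \pi(L'_n)=-r^{-1}c^nt^{rn}D,\qquad r\in\Z\setminus\{0\},\quad c\in\C^\times.
\]
Composing the identification with some $e^{s\ad\dd}$, we may assume that $c=1$.

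The symbols of $\Vir'_1$ then vanish at $x=0$, so $\Vir'_1\subseteq\g_{(0)}$.
By Lemma~\ref{lem:witt}, $P$ lies in the space $L^\vee$ formed with respect to
$\Vir'$. By Proposition~\ref{prop:simple} and Lemma~\ref{lem:dual}, $P'$ has
finite codimension in that space. Hence $P\cap P'\ne0$, and $P=P'$. The
identification thus extends to an isomorphism $\g'\to\g$, so $\g=\g'$. From now
on, $\sigma'$ denotes the transported automorphism, which is conjugate to the
standard one.

The automorphism $\sigma'$ fixes $\dd'$, which spans the even part of
$\g/\g_{(0)}$. So $\sigma'$ acts trivially on this line. On $L$ it equals
$e^{2\pi i\ad\dd'}$, and it therefore multiplies the symbol of $L_1$ by
$e^{2\pi i/r}$. It follows that $r=\pm1$, and that $Y=r\dd'-\dd$ has zero
symbol.

Consider the automorphisms $u(s)=e^{-s\ad\dd}e^{sr\ad\dd'}$ of $L$. For fixed
$y$, the vector $u(s)y$ is an analytic function of $s$ with values in a
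finite-dimensional space. We have
\[
 \frac{du}{ds}=(\ad Y_s)u,\qquad Y_s=e^{-s\ad\dd}Y,\qquad
 u(0)=1,\qquad u(2\pi i)=\sigma^{-1}(\sigma')^r.
\]
Every $Y_s$ has zero symbol and so lies in $\g_{(0)}$. By uniqueness for linear
differential equations, $u(s)$ preserves $L\cap\g_{(j)}$ and satisfies the same
equation on $L/(L\cap\g_{(j)})=\g/\g_{(j)}$.

Let $\g=\widehat K_N$. The degree-zero component of $Y_s$ lies in
$\mathfrak{so}_N$, so $Y_s$ has trace zero on the odd part of $\g/\g_{(0)}$.
Hence $u(s)$ has determinant one there. The determinant of $\tau_{\epsilon/2}$
on this space is $(-1)^\epsilon$, so $\epsilon=\epsilon'$.

Let $\g=\widehat S_N$. For $z\in\out$, the derivative of $u(s)zu(s)^{-1}$ on
each $\g/\g_{(j)}$ lies in the image of $\ad\g_{(0)}$. Hence $u(s)$ acts
trivially on $\Der\g/\g\simeq\out$, and the actions of $\sigma$ and
$(\sigma')^r$ on $\out$ agree. The automorphism $\tau_b$ acts semisimply on
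$\out$. Its eigenvalues are $1$ and $e^{2\pi ib}$, together with
$e^{-2\pi ib}$ when $N=2$. The logarithmic automorphism acts unipotently and
nontrivially, since $[E,\nu\dd_x]=N\nu\dd_x$. Comparing conjugacy classes gives
the assertion. For $\widehat W_N$ and $\widehat E$ there is only one standard
automorphism.
\end{proof}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
If (a) fails, Corollary~\ref{cor:cuspidal} and Theorem~\ref{thm:exhaustion}
give (b). The listed algebras are simple by Proposition~\ref{prop:simple}. The
degree in $t$ is a Virasoro $\Z$-grading with bounded components on the Witt
and both kinds of special algebras; for the logarithmic ones, see the next
proof. For the contact and Cheng--Kac algebras, use the eigenspaces of
$2\dd_x$. Consequently every finitely generated subalgebra of a listed algebra
has at most linear growth, which excludes (a).

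Proposition~\ref{prop:iso} shows that there are no isomorphisms beyond those
stated. Conversely, the substitutions $\xi_N\mapsto t\xi_N$ and
$t\mapsto t^{-1}$ change $B$ by $\pm1$ and replace it by $-B-2$, respectively.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:log}]
In the coordinates $y=(1-\nu)x$ and $t=e^y$, we have $e^{nx}=t^n(1+n\nu y)$ and
$\dd_x=(1-\nu)D$, while the old operator $E$ becomes $E-N\nu yD$. Substitution
in \eqref{eq:stdvir} cancels the terms containing $y$ and gives
\eqref{eq:logvir}.

Put $\mathfrak S=\mathfrak S(t^{-1}(1+\nu))$, $u=1-\nu$, and
$\Lambda=\Lambda(\xi_1,\ldots,\xi_N)$. The operator $\ad L_0$ is invertible on
each component of nonzero $t$-degree, so these components lie in
$\mathfrak S^\circ$. The component of degree zero is
$\Lambda D\oplus\widetilde S(N)$, where
\[
 \widetilde S(N)=\{uX:X\in\Der\Lambda,\ \diver X=0\}.
\]
This finite-dimensional algebra is simple \cite[\S3.3]{Kac77}; for $N=2$ it is
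$\mathfrak{osp}(1|2)$. The ideal $\mathfrak S^\circ$ contains its nonzero
element $[tu\dd_1,t^{-1}u\xi_1\dd_2]$, and hence all of it. It therefore
contains the fields $[u\dd_i,fD]=u\dd_i(f)D$, which span a hyperplane in
$\Lambda D$. It does not contain $\nu D=\nu\dd_x\notin\widehat S_N$. So
$\mathfrak S^\circ$ is a perfect ideal of codimension one, and it is the
derived algebra.

In every nonlogarithmic row of the table, $\sigma$ is semisimple, so $\dd_x$
is diagonalizable on $\LL(\dd_x,\sigma)$. Its eigenspaces give a Virasoro
grading of finite type. Conversely, suppose that $S^{\log}(1,N)$ had such a
grading with diagonalizable $\ad L_0$. It contains no free Lie algebra of rank
two, so Corollary~\ref{cor:cuspidal} and Theorem~\ref{thm:exhaustion} would
identify it with a nonlogarithmic entry. This contradicts
Proposition~\ref{prop:iso}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:growth} and Theorem~\ref{thm:bounded}]
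The degree-$n$ part of a free Lie algebra on two generators has dimension
asymptotic to $2^n/n$. If both generators have degree $\gamma$, this part lies
in $L^{n\gamma}$. Either hypothesis of the corollary thus excludes (a).
Theorem~\ref{thm:bounded} follows from Proposition~\ref{prop:bounded} and
Lemma~\ref{lem:strings}(4).
\end{proof}

\subsection{Further questions}
\begin{question}[Infinitely many cosets]
Finite type cannot be dropped from Theorem~\ref{thm:main}. If
$\Z\subset\Gamma\subset\C$ with $\Gamma\simeq\Z^2$, the Virasoro relations on a
basis indexed by $\Gamma$ define a simple Lie algebra of quadratic growth.
Theorem~\ref{thm:bounded} controls each coset of such an algebra, but we do not
classify the algebras of infinite type. What is the list?
\end{question}

\begin{question}[The Virasoro subalgebra]
Our proofs require $\Vir$ to be a graded subalgebra. Does
Theorem~\ref{thm:main} hold for a $\Z$-graded algebra containing an arbitrary
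copy of $\Vir$? The classification of the embeddings of $\Vir$ in a given
algebra, raised in \cite[Further question~3]{CLY}, is also not addressed here.
\end{question}

\end{document}
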